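\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
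\DeclareMathOperator{\Pic}{Pic}

\title[Voevodsky's conjecture for powers of elliptic curves]{Voevodsky's conjecture holds for powers of elliptic curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $E$ is any elliptic curve in positive characteristic, then every numerically trivial cycle on $E^n$ is smash-nilpotent, for all $n$ and in all codimensions. More generally, Voevodsky's conjecture passes from a variety $X$ to $X\times E^n$ whenever $j(E)$ is transcendental over a field of definition of $X$. The proof constructs explicit rational equivalences between Hecke correspondences, and uses them to control the action of Frobenius on the Chow groups of Kuga--Sato varieties.
\end{abstract}

\maketitle

\section{Introduction}

A cycle $z$ with rational coefficients on a smooth projective variety $X$ is \emph{smash-nilpotent} if some power $z^{\times m}=z\times\dots\times z$ is rationally trivial on $X^m$. Voevodsky \cite{Voe} and Voisin \cite{Voi} showed that algebraically trivial cycles have this property, and Voevodsky proposed that much more is true.

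\begin{conjecture}[{\cite[Conjecture 4.2]{Voe}}]\label{conj}
Every numerically trivial cycle on a smooth projective variety is smash-nilpotent.
\end{conjecture}

Our main result settles this for a family of abelian varieties of unbounded dimension.

\begin{theorem}\label{thm:main}
Let $E$ be an elliptic curve over an algebraically closed field of characteristic $p>0$. Then Conjecture \ref{conj} holds for $E^n$, for every $n$ and in every codimension.
\end{theorem}

When $j(E)\in\Fp$, this follows from work of Spiess \cite{Spi} and Kahn \cite{Kah03}: rational and numerical equivalence agree on products of elliptic curves over finite fields. The new case is that of transcendental $j$-invariant, where we prove more.

\begin{theorem}\label{thm:product}
Let $\Omega_0\subset\Omega$ be algebraically closed fields of characteristic $p>0$. Let $X$ be a smooth projective variety over $\Omega_0$, and $E$ an elliptic curve over $\Omega$ with $j(E)\notin\Omega_0$. If Conjecture \ref{conj} holds for $X$, then it holds for $X_\Omega\times E^n$ for every $n$.
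\end{theorem}

No assumption is made on the motive of $X$, nor on the powers of $X$. For instance, $X$ can be an arbitrary surface.

Kahn \cite{Kah24} surveys the known cases of Conjecture \ref{conj}. On a general abelian variety they are divisors, zero-cycles, cycles on which $[-1]$ acts by $-1$ (Kahn--Sebastian \cite{KS}), and one-cycles (Sebastian \cite{Seb}). This covers abelian threefolds, but it does not cover cycles of codimension two on $E^4$. These results rest on the fact that a cycle in an oddly finite-dimensional motive is smash-nilpotent \cite{Kim}. The motive of $E^n$ is a sum of Tate twists of motives $V_k$ with cohomology $\Sym^kH^1(E)$, and for $k$ even $V_k$ is evenly finite-dimensional, so that fact does not apply.

Our starting point was Corradini's paper \cite{Cor}. It proves a tropical form of the Voevodsky--Voisin theorem by an explicit rational equivalence, and asks whether constructions of that kind can shed light on Conjecture \ref{conj} itself. We use no tropical geometry, but we also proceed by letting the variety vary and writing down a rational equivalence. Theorems \ref{thm:main} and \ref{thm:product} both reduce to the following statement, which is made precise in Proposition \ref{prop:vanish}.

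\begin{proposition}\label{prop:intro}
Consider the universal elliptic curve over the modular curve of level $3$ or $4$ in characteristic $p$, and let $k,l$ be positive multiples of $3$. For any smooth projective $T$ and $T'$, the product of a cycle in $V_k\otimes h(T)$ and a cycle in $V_l\otimes h(T')$ has zero component in $V_{k+l}\otimes h(T\times T')$.
\end{proposition}

The reason is a mismatch of weights. Over the modular curve, $V_k$ has its cuspidal cohomology in weight $k+1$, and $(k+1)+(l+1)\neq k+l+1$. Comparing eigenvalues of Frobenius on Chow groups is a method due to Soul\'e \cite{Sou}. It normally requires a finite-dimensional motive, and Kuga--Sato varieties are not known to have one. We obtain the required polynomial equation for Frobenius from relations among Hecke correspondences modulo rational equivalence.

\begin{remark}
We construct these relations from Chern classes on a linear space of quasimaps between two elliptic curves. Such spaces, and the principle that classes coming from an ambient projective space have no primitive part, are borrowed from Gromov--Witten theory \cite{Giv,CKM}. Marian, Oprea and Pandharipande \cite{MOP} used Quot schemes in a similar spirit to relate Noether--Lefschetz loci. The closest recent work is that of Du \cite{Du}, who proves modularity of Heegner cycles in the Chow groups of Kuga--Sato varieties, and of Oberdieck \cite{Obe}, on quasimodularity conjectures for Gromov--Witten classes in families of abelian varieties. We do not use their results.
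\end{remark}

\begin{remark}
We do not prove Theorem \ref{thm:main} in characteristic zero. There the product in Proposition \ref{prop:intro} is a generalised Gross--Kudla--Schoen cycle, which is not expected to vanish. Nor do we treat products of elliptic curves whose $j$-invariants are transcendental but algebraically dependent.
\end{remark}

Section \ref{section:background} collects background. Section \ref{section:results} first deduces the theorems from Proposition \ref{prop:intro}, and then proves that proposition. Section \ref{section:applications} gives applications.

\section*{Notation}
Chow groups have rational coefficients, and motives are contravariant. If $E$ is an elliptic curve over a base, then $E^k$ is its $k$-th fibre power over that base. The letter $N$ always denotes $3$ or $4$, and is invertible on all our schemes.

\section{Background}\label{section:background}

\subsection{Smash-nilpotence}

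Smash-nilpotent cycles form a vector subspace which is stable under correspondences and contains the algebraically trivial cycles \cite{Voe}. Let $\Omega_0\subset\Omega$ be algebraically closed fields, and $X$ a smooth projective variety over $\Omega_0$. By spreading out, every cycle on $X_\Omega$ is algebraically equivalent to one coming from $X$. Hence, if Conjecture \ref{conj} holds for $X$, it holds for $X_\Omega$.

\subsection{The motive of an elliptic curve}\label{section:motive}

Let $E$ be an elliptic curve over a field, or over a smooth connected curve. In the category of relative Chow motives, we have by \cite{DM,Kun}
\[
h(E)=\one\oplus H\oplus\one(-1),\qquad \Sym^2H\cong\one(-1),\qquad \Sym^3H=0,
\]
where $H$ is the image of $\frac12(1-[-1]^*)$. Translations by torsion sections act trivially on $h(E)$. An isogeny $\phi$ induces an isomorphism $\phi^*$ on $H$, and $\hat\phi^*=\phi_*$ there. We write $V_k\subset H^{\otimes k}$ for the antisymmetric part; its cohomology is $\Sym^kH^1(E)$.

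Let $\sigma\in S_d$ act on $H^{\otimes d}$ as $\mathrm{sgn}(\sigma)\sigma$. By Schur--Weyl duality, the kernel of the action of $\Q[S_d]$ on $(\Q^2)^{\otimes d}$ is generated by the antisymmetriser on three letters. Since $\Sym^3H=0$, we obtain the following principle:
\begin{equation}\label{eq:transfer}
\text{an element of $\Q[S_d]$ which kills $(\Q^2)^{\otimes d}$ also kills $H^{\otimes d}$.}
\end{equation}
In this dictionary $V_k$ corresponds to $\Sym^k\Q^2$. It follows that $h(E^n)$ is a direct sum of Tate twists of the $V_k$, and that $V_k$ is evenly or oddly finite-dimensional of rank $k+1$.

Suppose that $E$ has a full level $N$ structure, and put $G=(\Z/N)^2=E[N]$. The group $\Gamma_k=(G\rtimes\{\pm1\})^k\rtimes S_k$ acts on $E^k$. Let $\epsilon$ be the character of $\Gamma_k$ which is trivial on translations, equal to $-1$ on each of the $k$ inversions, and equal to the sign on $S_k$. The associated idempotent $\Pi_k\in\Q[\Gamma_k]$ cuts out $V_k$ from $h(E^k)$.

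\subsection{Kuga--Sato varieties}\label{section:KS}

Let $Y$ be the moduli scheme over $\Z[1/N,\zeta_N]$ of elliptic curves with a full level $N$ structure of Weil pairing $\zeta_N$, and let $\cE\to Y$ be the universal curve. For $k\geq1$, Deligne \cite{Del69} constructed a smooth projective $\Gamma_k$-equivariant compactification $W_k$ of $\cE^k$; see also \cite[\S\S2--4]{Sch} and, for the integral model, Conrad's appendix to \cite{BDP}. Let $M_k=(W_k,\Pi_k)$ be Scholl's Chow motive. We need two facts about it.

\begin{enumerate}[label=(\roman*)]
\item The cohomology of $M_k$ is concentrated in degree $k+1$. Restriction to $\cE^k$ identifies it with the parabolic subspace of $H^1(Y,\Sym^kH^1(\cE/Y))$ \cite[Theorem 1.2.1]{Sch}. Over $\C$, its holomorphic part is the space $S_{k+2}(\Gamma(N))$ of cusp forms.
\item Over each cusp, the fibre of $W_k$ is stratified by split tori. These are indexed by the simplices of a triangulation of $(\R/N\Z)^k$, obtained from the subdivision into unit cubes by starring successively at the centres of the cubes of dimension $k,k-1,\dots,2$. This is the toric description of Deligne's blow-ups of the singularities $x_1y_1=\dots=x_ry_r$. The group $\Gamma_k$ acts through $(\Z/N\rtimes\{\pm1\})^k\rtimes S_k$, and $\epsilon$ is the determinant of the linear part.
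\end{enumerate}

Now work over an algebraically closed field. For a variety $T$, put
\[
A_k(T):=\Pi_kCH(\cE^k\times T).
\]
The next lemma is a form of Scholl's analysis of the boundary \cite[\S3]{Sch}; compare \cite{Wil}.

\begin{lemma}\label{lem:boundary}
Restriction induces an isomorphism $\Pi_kCH(W_k\times T)\to A_k(T)$.
\end{lemma}

\begin{proof}
By the localisation sequence, it suffices to show that $\Pi_k$ kills $\bigoplus_OCH(O\times T)$, where $O$ runs over the boundary tori. Each $CH(O\times T)$ is generated by pull-backs from $T$, so the stabiliser of $O$ acts trivially on it. We therefore only need a reflection preserving each simplex.

A simplex is spanned by the centres of a possibly empty chain of cubes $C_1\subset C_2\subset\cdots$ of dimension at least two, together with an edge, a vertex, or nothing; the edge or vertex lies in $C_1$. In the case of an edge, reflect in its perpendicular bisector. If there is neither an edge nor a vertex, do the same with any edge of $C_1$. In the case of a vertex and a nonempty chain, exchange two edges of $C_1$ at that vertex. For a vertex alone, reflect in a coordinate hyperplane through it.
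\end{proof}

Applying the lemma twice gives
\begin{equation}\label{eq:End}
\End(M_k)=(\Pi_k\times\Pi_k)\,CH^{k+1}(\cE^k\times\cE^k).
\end{equation}
This ring acts on $A_k(T)$ for $T$ smooth and projective. By Manin's identity principle, its elements are determined by these actions. If a cycle on $\cE^k\times\cE^k$ is proper over both factors, then it acts on $A_k(T)$ by the usual pull-back and push-forward formula on $\cE^k$, because its closure in $W_k\times W_k$ adds no point with either coordinate in $\cE^k$.

\section{Results}\label{section:results}

\subsection{Outline of proof}

Fix an algebraically closed field $\Omega_0$ of characteristic $p$. Take $N=4$ if $p$ is odd, and $N=3$ if $p=2$. For smooth projective varieties $T,T'$ over $\Omega_0$, there is a product
\[
A_k(T)\times A_l(T')\longrightarrow A_{k+l}(T\times T'),\qquad (z,z')\longmapsto\Pi_{k+l}(z\times_Yz').
\]
Here $z\times_Yz'$ is the intersection product of the pull-backs of $z$ and $z'$ to $\cE^{k+l}\times T\times T'$. The precise form of Proposition \ref{prop:intro} is the following.

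\begin{proposition}\label{prop:vanish}
If $k$ and $l$ are positive multiples of $3$, this product is zero.
\end{proposition}

We prove it in three steps. Section \ref{section:hecke} shows that Hecke correspondences with homologically trivial coefficients are nilpotent. Section \ref{section:relation} constructs a rational equivalence which expresses each Hecke correspondence of large degree through those of smaller degree, up to such nilpotent terms. The number of correspondences left over is exactly the number which are independent in cohomology. Section \ref{section:frobenius} reduces modulo $p$ and deduces that Frobenius has the expected weight on $A_k(T)$.

We first explain how the theorems follow. Proposition \ref{prop:vanish} only controls the highest-weight component of a product, so we need to know that this component detects nilpotence. The idea of passing to highest-weight components comes from invariant theory; for its use with cycles on abelian varieties, compare \cite{OS}.

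\begin{lemma}\label{lem:cartan}
Let $E$ be an elliptic curve with level structure and $X$ a smooth projective variety over a field. Let $z\in\Pi_kCH^r(E^k\times X)$. If $\Pi_{km}z^{\times m}=0$ on $E^{km}\times X^m$, then $z^{\times M}=0$ for $M=(k+1)(m-1)+1$.
\end{lemma}

\begin{proof}
View $(\Q^2)^{\otimes kM}$ as a product of $M$ blocks of size $k$. Let $e$ be the product of the symmetrisers of the blocks. For a set $I$ of $m$ blocks, let $e_I$ be the symmetriser of their $km$ factors. These are orthogonal projections for the standard inner product, and each $e_I$ commutes with $e$.

Choose pairwise independent vectors $v_0,\dots,v_k\in\Q^2$. Their $k$-th powers span $\Sym^k\Q^2$, so the image of $e$ is spanned by the tensors $v_{i_1}^k\otimes\dots\otimes v_{i_M}^k$. In each of these some index occurs at least $m$ times, so the tensor is fixed by some $e_I$. Hence $\Sigma=\sum_Ie_Ie$ is positive definite on the image of $e$, and $e=P(\Sigma)\Sigma$ for some $P\in\Q[t]$.

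By \eqref{eq:transfer}, the same identity holds on $H^{\otimes kM}\otimes h(X^M)$. There $e$ fixes $z^{\times M}$, while each $e_I$ kills it by hypothesis.
\end{proof}

Let $K=\Omega_0(Y)$, and let $E$ be the generic fibre of $\cE$.

\begin{proposition}\label{prop:nil}
Let $X$ be smooth and projective over $\Omega_0$, and let $k\geq1$. Every element of $\Pi_kCH^r((E^k\times X)_{\overline K})$ is smash-nilpotent.
\end{proposition}

\begin{proof}[Proof, assuming Proposition \ref{prop:vanish}]
For an extension $L$ of $K$, put
\[
R_L=\bigoplus_{m\geq0}s_m\Pi_{km}\,CH^{rm}\big((E^k\times X)^m_L\big),
\]
where $s_m$ averages over the permutations of the $m$ copies of $E^k\times X$. The projectors $s_m$ and $\Pi_{km}$ commute. The exterior product, followed by these two projectors, makes $R_L$ a commutative graded ring. If $z$ has degree one, then $z^{\times m}$ is symmetric, so $z^m=\Pi_{km}z^{\times m}$.

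Let $x\in R_K$ be homogeneous of degree $m>0$. Taking a closure and applying $\Pi_{3km}$ extends $x^3$ to an element of $A_{3km}(X^{3m})$. Proposition \ref{prop:vanish} then gives $x^6=0$.

A class $z$ as in the statement is an element of degree one in $R_L$, for some finite normal extension $L/K$. Because Chow groups have rational coefficients, $R_K$ is the ring of invariants of $\mathrm{Aut}(L/K)$ in $R_L$. Thus $z$ is a root of $\prod_\sigma(t-\sigma z)$, whose coefficients, apart from the leading one, are homogeneous elements of $R_K$ of positive degree. These are nilpotent, so $z$ is nilpotent in $R_L$. Now apply Lemma \ref{lem:cartan}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:product}, assuming Proposition \ref{prop:vanish}]
Consider the curve of Theorem \ref{thm:product}, with any level structure. Its $j$-invariant is transcendental over $\Omega_0$, so it is a base change of the generic curve $E_{\overline K}$. We may therefore assume that $\Omega=\overline K$.

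The motive of $X_\Omega\times E^n$ is a direct sum of Tate twists of the motives $V_k\otimes h(X_\Omega)$. Decompose a numerically trivial cycle accordingly. Its components with $k\geq1$ are smash-nilpotent by Proposition \ref{prop:nil}. Its components with $k=0$ are numerically trivial cycles on $X_\Omega$, and are smash-nilpotent by hypothesis. This proves Theorem \ref{thm:product}.

Taking $\Omega_0=\Fp$ and $X$ a point proves Theorem \ref{thm:main} when $j(E)\notin\Fp$. Otherwise $E$ comes from a finite field, and numerically trivial cycles on $E^n_{\Fp}$ vanish by \cite{Spi,Kah03}. The conjecture then persists after extension of the field.
\end{proof}

\subsection{Hecke correspondences}\label{section:hecke}

In this section and the next we work over $\overline\Q\subset\C$, and fix $k\geq1$. An isogeny between two points of $Y$ is \emph{compatible} if it carries the first level structure to the second. By the Weil pairing, its degree is then $1$ modulo $N$. Since $(\Z/N)^\times=\{\pm1\}$, every compatible isogeny is uniquely of the form $r\phi$, where $\phi$ is cyclic and compatible, and $r\in\Z$ is $1$ modulo $N$.

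For $m\equiv1\pmod N$, let $Y_m$ be the connected modular curve classifying compatible cyclic isogenies $\phi:E\to E'$ of degree $m$. The source and target maps $a,b:Y_m\to Y$ are finite \'etale. Let $D_m\subset Y\times Y$ be the image of $Y_m$. At the geometric generic point of $D_m$ we have $\Hom(E,E')=\Z\phi$, and $-\phi$ is not compatible. So the curves $D_m$ are distinct, and $Y_m\to D_m$ is birational.

\begin{definition}
A \emph{decorated correspondence} of degree $m$ is a connected finite \'etale cover $C\to Y_m$, together with a morphism $u:b^*V_k\to a^*V_k$ of relative Chow motives over $C$. It is \emph{negligible} if $u$ is zero on the cohomology of the fibres.
\end{definition}

The morphism $u$ is a cycle class of codimension $k$ on $a^*\cE^k\times_Cb^*\cE^k$. By \eqref{eq:End}, its push-forward to $\cE^k\times\cE^k$ is an element $[u]\in\End(M_k)$, which acts on $A_k(T)$ as $a_*\circ u\circ b^*$. We write $\tau_m=[\phi^*]$ for the element defined by $C=Y_m$ and $u=\phi^*$. Let $\mathbb T$ be the span of the $\tau_m$, and let $\cN$ be the span of the classes of negligible correspondences.

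\begin{lemma}\label{lem:hecke}
\begin{enumerate}[label=(\roman*)]
\item Every decorated correspondence has the form $u=c\phi^*+u_0$, with $c\in\Q$ and $u_0$ negligible. Moreover, $\mathbb T$ is a subring of $\End(M_k)$.
\item The elements of $\cN$ are nilpotent, and act as zero on the cohomology of $M_k$.
\item The $\tau_m$ with $m<(N-2)k$ act on the cohomology of $M_k$ by linearly independent operators.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The monodromy group of $C$ has finite index in $SL_2(\Z)$, so it acts absolutely irreducibly on $\Sym^kH^1$. The first claim follows from Schur's lemma. By base change, decorated correspondences compose by taking fibre products over $Y$. On each component of $Y_m\times_YY_{m'}$, the composite isogeny is $r\phi''$ with $\phi''$ cyclic and compatible, and $[r]^*=r^k$ on $V_k$. Hence $\tau_m\tau_{m'}\in\mathbb T$. Finally, $\tau_1$ is the identity.

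(ii) Over a connected curve $C$, the endomorphisms $u$ of $V_k$ which vanish on cohomology form an ideal. All positive powers of such a $u$ have trace zero. As $V_k$ is evenly or oddly finite-dimensional of rank $k+1$, the Cayley--Hamilton identity gives $u^{k+1}=0$; see \cite[\S7]{Kim} and \cite[\S7.2]{AK}. By the Nagata--Higman theorem, every product of $\nu=2^{k+1}$ elements of this ideal vanishes.

Now compose $\nu$ negligible correspondences. On each component of the iterated fibre product, the isogenies identify all the copies of $V_k$, and the composite is a product of $\nu$ elements of the ideal. Thus $\cN^\nu=0$. The second claim follows from fact (i) of Section \ref{section:KS}, since a negligible correspondence induces the zero map of local systems.

(iii) For $n\equiv1\pmod N$, put $T_n=\sum r^k\tau_{n/r^2}$, summed over the integers $r\equiv1\pmod N$ with $r^2\mid n$. This is the sum over all compatible isogenies of degree $n$, so it acts on $S_{k+2}(\Gamma(N))$ as the classical Hecke operator. If $f=\sum a_n(f)e^{2\pi in\tau/N}$, then $a_1(T_nf)=a_n(f)$.

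The compactified curve $X(N)$ is $\PP^1$, and its Hodge bundle $\omega$ has degree $N-2$. So $S_{k+2}(\Gamma(N))=H^0(\omega^k\otimes\Omega^1)$ is the space of sections of a line bundle of degree $(N-2)k-2$ on $\PP^1$. It therefore contains a form vanishing to each order $1,\dots,(N-2)k-1$ at infinity. Hence the functionals $a_n$, and the operators $T_n$, with $n<(N-2)k$ are linearly independent. These $T_n$ are related to the $\tau_m$ by a unitriangular matrix.
\end{proof}

\subsection{Construction of the rational equivalence}\label{section:relation}

\begin{proposition}\label{prop:relation}
If $n\equiv1\pmod N$ and $n>(N-2)k$, then $\tau_n\in\sum_{m<n}\Q\tau_m+\cN$.
\end{proposition}

We shall describe the graphs of isogenies of degree at most $n$ as a zero locus in a projective bundle, and then compute the corresponding Chern class in two ways.

\subsubsection{Equivariant quasimaps}

Let $S\to Y\times Y$ be a finite \'etale cover, to be specified shortly. Let $\pi:E\to S$ and $\pi':E'\to S$ be the pull-backs of $\cE$ along the two projections. The group $G$ acts on both by translation. Put $L=\cO_E(N\cdot0)$ and $L'=\cO_{E'}(N\cdot0)$.

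The theta groups of $L$ and $L'$ are central extensions of $G$ by $\mathbb G_m$, whose commutator is the Weil pairing \cite{Mum}. The push-out of the first along the $n$-th power map acts on $L^n$, and has the same commutator because $n\equiv1\pmod N$. Two such extensions become isomorphic on a torsor under $\Hom(G,\mathbb G_m)$, and we take this torsor for $S$. A single theta group now acts on $L^n$ and on $L'$, with its centre acting by weight one. In particular, every tensor construction of total weight zero is $G$-equivariant.

Let $B=\pi'_*L'$. The curve $E'$ is embedded in the bundle $\PP(B^\vee)$ of lines in $B^\vee$, as a plane cubic if $N=3$, and as an intersection of two quadrics if $N=4$. Its equations form a subbundle $I\subset\Sym^eB$ of rank $N-2$, where $e=6-N$. Note that $e(N-2)=N$.

Suppose that a $G$-equivariant bundle $\mathcal F$ on $E$ is fibrewise a sum of line bundles of positive degree. By Riemann--Roch on $E/G$, the sheaf $(\pi_*\mathcal F)^G$ is locally free of rank $\deg\mathcal F/N^2$, and commutes with base change. In particular,
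\[
\mathcal S=(\pi_*L^n\otimes B^\vee)^G
\]
has rank $n$. A nonzero element $s$ of a fibre of $\mathcal S$ defines a $G$-equivariant rational map from $E$ to $\PP(B^\vee)$. We call $s$ a \emph{solution} if it satisfies the equations $I$, that is, if this map lands in $E'$.

\begin{lemma}\label{lem:solutions}
Over a geometric point of $S$, the map defined by a solution $s$ is a translate of a compatible isogeny $\phi$ of degree at most $n$. The degree is $n$ if and only if $s$ has no base point. Every compatible isogeny of degree $n$ arises from a finite nonempty set of lines $[s]$.
\end{lemma}

\begin{proof}
The map extends to a morphism $\psi:E\to E'$, so it is a translate of a homomorphism $\phi$. Equivariance says that $\phi$ is the identity on $G$; in particular $\phi\neq0$. If $D$ is the base divisor of $s$, then $\psi^*L'\cong L^n(-D)$, so $N\deg\phi=Nn-\deg D$.

Conversely, let $\phi$ be compatible of degree $n$, and put $\psi_c=\phi+c$ for $c\in E'$. The line bundle $\psi_c^*L'\otimes L^{-n}$ is $G$-equivariant of degree zero, so it defines a point $\delta(c)\in\Pic^0(E/G)$. The solutions inducing $\psi_c$ are the equivariant trivialisations of this bundle. There is thus one line of them if $\delta(c)=0$, and none otherwise. The composite of $\delta$ with $\Pic^0(E/G)\to\Pic^0(E)$ is a translate of $\pm N\hat\phi$. Hence $\delta$ is finite and surjective.
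\end{proof}

\subsubsection{Marked points}

Let $U\subset E^k$ be the complement of the divisors $\xi_i=\pm\xi_j+g$, for $i\neq j$ and $g\in G$. It is $\Gamma_k$-stable. Each removed divisor is fixed pointwise by the involution
\[
(\xi_i,\xi_j)\longmapsto(\pm\xi_j+g,\ \pm(\xi_i-g)),
\]
on which $\epsilon$ is $-1$. So $\Pi_k$ kills cycles supported on such a divisor, and
\begin{equation}\label{eq:inject}
\Pi_kCH(E^k\times_SE'^k)\longrightarrow CH(U\times_SE'^k)\quad\text{is injective},
\end{equation}
where $\Pi_k$ acts on the first factor.

Consider the smooth variety
\[
\mathcal P=\PP(\mathcal S)\times_SU\times_SE'^k,\qquad\dim\mathcal P=n+2k+1,
\]
with points $([s],\xi,\eta)$. A point $\eta_i\in E'$ is a line $L'^{-1}_{\eta_i}\subset B^\vee$. Evaluating $s$ at $\xi_i$ modulo this line gives a section $\sigma_1$ of
\[
\mathcal V_1=\bigoplus_{i=1}^k\cO(1)\otimes L^n_{\xi_i}\otimes\big(B^\vee/L'^{-1}_{\eta_i}\big),\qquad\operatorname{rank}\mathcal V_1=(N-1)k.
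\]
Let $Z_1$ be its zero scheme.

Substituting $s$ into the equations of $E'$ gives a section of $\cO(e)\otimes(\pi_*L^{ne}\otimes I^\vee)^G$. On $Z_1$, the vector $s(\xi_i)$ lies in a line on which these equations vanish. So this section vanishes at $\xi_i$, and by equivariance it vanishes along $\xi_i+G$. These orbits are disjoint over $U$. Writing $\Delta=\sum_i(\xi_i+G)$, we obtain on $Z_1$ a section $\sigma_2$ of
\[
\mathcal V_2=\cO(e)\otimes\big(\pi_*L^{ne}(-\Delta)\otimes I^\vee\big)^G.
\]
The line bundle $L^{ne}(-\Delta)$ has degree $Nne-N^2k$, which is positive precisely because $n>(N-2)k$. Hence $\mathcal V_2$ is a vector bundle on all of $\mathcal P$, of rank $n-(N-2)k$.

Let $Z\subset Z_1$ be the zero scheme of $\sigma_2$. Its points are the triples for which $s$ is a solution and $s(\xi_i)$ lies in the line $\eta_i$ for every $i$. The two ranks add up to $n+k$. Taking localised top Chern classes \cite[\S14.1]{Ful}, first for $\sigma_1$ and then for $\sigma_2$, we obtain a class
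\[
\zeta\in CH_{k+1}(Z)\quad\text{with image}\quad c_{\mathrm{top}}(\mathcal V_2)\,c_{\mathrm{top}}(\mathcal V_1)\cap[\mathcal P]\quad\text{in }CH_{k+1}(\mathcal P).
\]

\subsubsection{The relation}

\begin{proof}[Proof of Proposition \ref{prop:relation}]
Represent $\zeta$ by a cycle on $Z$. Push it forward to $U\times_SE'^k$, take its closure in $E^k\times_SE'^k$, and push forward again to $\cE^k\times\cE^k$. Call the resulting cycle $\Xi$.

We first show that $(\Pi_k\times\Pi_k)\Xi=0$. Let $\iota$ be the involution $\eta_1\mapsto-\eta_1$ of $\mathcal P$. The bundle $\mathcal V_2$ does not involve $\eta$. Since $L'$ is symmetric, $\iota$ also preserves the class of $\mathcal V_1$ in $K_0(\mathcal P)$. So the image of $\zeta$ in $CH(U\times_SE'^k)$ is invariant under $\iota$. As $\epsilon(\iota)=-1$, it is killed by the projector $\Pi_k$ of the second factor. The claim follows from \eqref{eq:inject}.

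We now compute $\Xi$ from its support. By Lemma \ref{lem:solutions}, $Z$ lies over $\bigcup_{m\leq n}D_m$. Write $\Xi=\sum_{m\leq n}\Xi_m$, with $\Xi_m$ supported over $D_m$. Push-forward along a finite surjective map is surjective on cycles with rational coefficients. So $\Xi_m$ lifts to a cycle on $a^*\cE^k\times_{Y_m}b^*\cE^k$. Applying both projectors, we get decorated correspondences $u_m$ on $Y_m$ with
\[
\sum_{m\leq n}[u_m]=0.
\]
By Lemma \ref{lem:hecke}(i), $[u_m]\in c_m\tau_m+\cN$, where $c_m\phi^*$ is the action of $u_m$ on the cohomology of a fibre. It remains to see that $c_n\neq0$.

At the geometric generic point of $D_n$, the universal isogeny $\phi$ is the only compatible isogeny of degree at most $n$. By Lemma \ref{lem:solutions}, the solutions there form a finite nonempty set of lines, and have no base points. So the fibre of $Z$ is supported on a finite nonempty union of graphs $\{\eta_i=\phi(\xi_i)+c\text{ for all }i\}$.

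Thus $Z$ has dimension $k+1$ over a neighbourhood of the generic point of $D_n$. It is cut out locally by $n+k$ equations in the smooth variety $\mathcal P$, and these must then form a regular sequence. Consequently $\zeta$ is the fundamental cycle of $Z$ over that neighbourhood. The geometric generic fibre of $\Xi_n$ is therefore a nonzero effective sum of such graphs. Each of them acts on $\Sym^kH^1$ as $\phi^*$, since translations act trivially on cohomology. Hence $c_n>0$.
\end{proof}

Call $k\geq1$ \emph{admissible} if $(N-2)k\not\equiv1\pmod N$. Every $k$ is admissible when $N=4$, and every multiple of $3$ is admissible when $N=3$.

\begin{corollary}\label{cor:hecke}
If $k$ is admissible, every element of $\mathbb T$ which acts as zero on the cohomology of $M_k$ is nilpotent in $\End(M_k)$.
\end{corollary}

\begin{proof}
By admissibility, no $\tau_m$ has $m=(N-2)k$. By Proposition \ref{prop:relation} and induction, any $t\in\mathbb T$ can be written as $t=\sum_{m<(N-2)k}c_m\tau_m+t'$ with $t'\in\cN$. If $t$ kills cohomology, then all the $c_m$ vanish, by Lemma \ref{lem:hecke}(ii) and (iii). So $t=t'$ is nilpotent.
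\end{proof}

\subsection{Frobenius}\label{section:frobenius}

We return to characteristic $p$. Put $q=p^2$, so that $q\equiv1\pmod N$. The curve $Y$, the level structure, the variety $W_k$ and the action of $\Gamma_k$ are all defined over $\mathbb F_q$. Let $F$ be the $q$-power Frobenius endomorphism of $W_k$, and also its base change to any extension of $\mathbb F_q$. It defines elements $F^*$ and $F_*$ of $\End(M_k)$, with $F^*F_*=F_*F^*=q^{k+1}$.

\begin{proposition}\label{prop:frobenius}
If $k$ is admissible, there is a nonzero polynomial $Q_k\in\Q[t]$, all of whose complex roots have absolute value $q^{(k+1)/2}$, such that $Q_k(F^*)=0$ in $\End(M_k)$.
\end{proposition}

\begin{proof}
Choose a place of $\overline\Q$ above $p$. Since $W_k$ is smooth and projective over $\Z[1/N,\zeta_N]$, specialisation gives a ring homomorphism
\[
\mathrm{sp}:\End(M_{k,\overline\Q})\longrightarrow\End(M_{k,\Fp}).
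\]
It is compatible with $\ell$-adic cohomology and with restriction to $\cE^k\times\cE^k$ \cite[\S20.3]{Ful}. By \eqref{eq:End}, we can compute $\mathrm{sp}(\tau_q)$ on this open subset, where the computation is the classical congruence relation.

Indeed, the moduli scheme of cyclic isogenies of degree $p^2$ is finite and flat over $Y$, and its fibre in characteristic $p$ has three components \cite[\S13.4]{KM}. On two of them, which have multiplicity one, the isogeny is the $q$-power Frobenius and its dual respectively. On the third, the isogeny is multiplication by $\pm p$. The first component contributes $F^*$. The second contributes $F_*$, because $\hat\phi^*=\phi_*$ on $H$. The third contributes a scalar. So for some $c\in\Q$,
\[
\mathrm{sp}(\tau_q-c)=F^*+F_*.
\]

Let $P\in\Q[t]$ be the characteristic polynomial of $\tau_q-c$ on the cohomology of $M_k$. By Corollary \ref{cor:hecke}, $P(\tau_q-c)^\nu=0$ for some $\nu$. Specialising, we find that $F^*$ is annihilated by
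\[
Q_k(t)=\Big(t^{\deg P}\,P\big(t+q^{k+1}/t\big)\Big)^\nu.
\]
The roots of $P$ are the numbers $\alpha+q^{k+1}/\alpha$, where $\alpha$ is an eigenvalue of Frobenius on the cohomology of $M_k$. So the roots of $Q_k$ are among the $\alpha$ and $q^{k+1}/\alpha$. This cohomology lies in $H^{k+1}(W_k)$, and therefore $|\alpha|=q^{(k+1)/2}$ in every complex embedding, by Deligne's theorem \cite{Del74}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
The integers $k$, $l$ and $k+l$ are admissible. The element $F^*$ acts on $A_k(T)$ as the pull-back along $F\times\mathrm{id}_T$. The projections from $\cE^{k+l}$ to $\cE^k$ and $\cE^l$ commute with $F$, as does $\Gamma_{k+l}$. Hence the product
\[
A_k(T)\otimes A_l(T')\longrightarrow A_{k+l}(T\times T')
\]
intertwines $F^*\otimes F^*$ with $F^*$. By Proposition \ref{prop:frobenius}, the source is annihilated by a polynomial in $F^*\otimes F^*$ whose roots have absolute value $q^{(k+l+2)/2}$. The target is annihilated by a polynomial in $F^*$ whose roots have absolute value $q^{(k+l+1)/2}$. These two polynomials are coprime, so the map is zero.
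\end{proof}

This completes the proof of Theorems \ref{thm:main} and \ref{thm:product}.

\section{Applications}\label{section:applications}

\subsection{Products with several elliptic curves}

Theorem \ref{thm:product} can be applied repeatedly.

\begin{corollary}\label{cor:many}
Let $\Omega_0\subset\Omega$ be algebraically closed fields of characteristic $p>0$. Let $E_1,\dots,E_r$ be elliptic curves over $\Omega$ whose $j$-invariants are algebraically independent over $\Omega_0$. Let $X$ be one of the following varieties over $\Omega_0$:
\begin{enumerate}[label=(\roman*)]
\item a smooth projective variety of dimension at most two;
\item an abelian threefold;
\item a product of elliptic curves defined over $\Fp$.
\end{enumerate}
Then Conjecture \ref{conj} holds for $X_\Omega\times E_1^{n_1}\times\dots\times E_r^{n_r}$, for all $n_1,\dots,n_r$.
\end{corollary}

\begin{proof}
The conjecture holds for $X$ by \cite{Voe}, \cite{KS} and \cite{Spi,Kah03} respectively; see \cite{Kah24}. Adjoin the $j(E_i)$ to $\Omega_0$ one at a time, and apply Theorem \ref{thm:product} at each step.
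\end{proof}

\begin{remark}
Kahn's theorem \cite{Kah03} applies to every abelian variety over a finite field which satisfies the Tate conjecture. The Tate conjecture for all such varieties is announced in \cite{OAI}. Granting it, one may take for $X$ any abelian variety defined over $\Fp$.
\end{remark}

\subsection{Cycles over the modular function field}

For cycles defined over the function field of $Y$ itself, the proof gives the exponent predicted by the Bloch--Beilinson conjectures. See \cite{Bro} for other results on these conjectures over function fields.

\begin{corollary}
Let $p$ be odd, let $K=\Fp(Y)$ be the function field of the modular curve of level $4$, and let $E$ be the universal elliptic curve over $K$. If $z$ and $z'$ are numerically trivial cycles on $E^n$ and $E^{n'}$, both defined over $K$, then $z\times z'$ is rationally trivial.
\end{corollary}

\begin{proof}
Let $k\geq1$. A class of codimension $r$ on $W_{k,\Fp}$ is defined over some $\mathbb F_{q^d}$, and $(F^*)^d$ multiplies it by $q^{dr}$ \cite{Sou}. By Proposition \ref{prop:frobenius}, $\Pi_kCH^r(W_{k,\Fp})=0$ unless $2r=k+1$. The same then holds for its quotient $\Pi_kCH^r(E^k)$.

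Now decompose $h(E^n)$ into summands $V_k(-j)$, on which $[2]^*$ acts by $2^{k+2j}$. A summand with $k\geq1$ contributes to $CH^i(E^n)$ only if $2(i-j)=k+1$, and the eigenvalue is then $2^{2i-1}$. A summand with $k=0$ contributes only if $i=j$. The eigenvalue is then $2^{2i}$, and the contribution injects modulo numerical equivalence.

So the only eigenvalues of $[2]^*$ on $CH^i$ of a power of $E$ are $2^{2i}$ and $2^{2i-1}$, and numerically trivial cycles have the second. If $z$ and $z'$ have codimensions $i$ and $i'$, then $z\times z'$ has eigenvalue $2^{2(i+i')-2}$. It must therefore vanish.
\end{proof}

\begin{thebibliography}{Kah24}

\bibitem[AK]{AK} Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}, Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, with an appendix by B.~Conrad, Duke Math. J. 162 (2013).

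\bibitem[Bro]{Bro} M.~Broe, \emph{The Beilinson--Bloch conjecture for some non-isotrivial varieties over global function fields}, arXiv:2509.03602.

\bibitem[CKM]{CKM} I.~Ciocan-Fontanine, B.~Kim and D.~Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).

\bibitem[Cor]{Cor} A.~Corradini, \emph{Algebraically trivial tropical cycles are smash-nilpotent}, arXiv:2608.21988.

\bibitem[Del69]{Del69} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki 355 (1969).

\bibitem[Del74]{Del74} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem[DM]{DM} C.~Deninger and J.~Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. reine angew. Math. 422 (1991).

\bibitem[Du]{Du} T.~Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties}, arXiv:2611.31153.

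\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Giv]{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem[Kah03]{Kah03} B.~Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ec. Norm. Sup. 36 (2003).

\bibitem[Kah24]{Kah24} B.~Kahn, \emph{Some remarks on the smash-nilpotence conjecture}, arXiv:2311.14362.

\bibitem[KS]{KS} B.~Kahn and R.~Sebastian, \emph{Smash-nilpotent cycles on abelian $3$-folds}, Math. Res. Lett. 16 (2009).

\bibitem[KM]{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, 1985.

\bibitem[Kim]{Kim} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).

\bibitem[K\"un]{Kun} K.~K\"unnemann, \emph{On the Chow motive of an abelian scheme}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.

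\bibitem[MOP]{MOP} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup. 50 (2017).

\bibitem[Mum]{Mum} D.~Mumford, \emph{On the equations defining abelian varieties I}, Invent. Math. 1 (1966).

\bibitem[Obe]{Obe} G.~Oberdieck, \emph{Gromov--Witten theory of abelian varieties in families and modular forms}, arXiv:2608.16737.

\bibitem[OAI]{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026.

\bibitem[OS]{OS} P.~O'Sullivan, \emph{Algebraic cycles on an abelian variety}, J. reine angew. Math. 654 (2011).

\bibitem[Sch]{Sch} A.~J.~Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem[Seb]{Seb} R.~Sebastian, \emph{Smash nilpotent cycles on varieties dominated by products of curves}, Compos. Math. 149 (2013).

\bibitem[Sou]{Sou} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).

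\bibitem[Spi]{Spi} M.~Spiess, \emph{Proof of the Tate conjecture for products of elliptic curves over finite fields}, Math. Ann. 314 (1999).

\bibitem[Voe]{Voe} V.~Voevodsky, \emph{A nilpotence theorem for cycles algebraically equivalent to zero}, Int. Math. Res. Not. (1995).

\bibitem[Voi]{Voi} C.~Voisin, \emph{Remarks on zero-cycles of self-products of varieties}, in Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179, 1996.

\bibitem[Wil]{Wil} J.~Wildeshaus, \emph{Chow motives without projectivity}, Compos. Math. 145 (2009).

\end{thebibliography}

\end{document}
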